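# The exact lower tail of the nonlinear stochastic heat equation on $\mathbb R^d$ and its density near zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how unlikely it is for the solution of the stochastic heat equation on $\mathbb R^d$ to be very small. The noise is white in time and correlated in space, the initial datum is a nonnegative measure, and the diffusion coefficient $\rho$ is nonlinear and comparable to a linear function. Under Dalang's condition we find the order of $-\log\mathbb P(u(t,x)\le e^{-s})$. It always lies between $s^2$ and $s^3$. Under the strengthened Dalang condition, for noise with no spatially constant component, we find the exact asymptotics. They depend on $\rho$ only through $\rho'(0)$. The density has the same logarithmic asymptotics and is positive on all of $(0,\infty)$. For short-range noise the rate is a constant times $s^{5/2}$ if $d=1$, $s^3/(\log s)^2$ if $d=2$, and $s^3$ if $d\ge3$. No exact solvability is used.

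## 1 Introduction

We consider the stochastic heat equation
$$
\Big(\frac{\partial}{\partial t}-\frac12\Delta\Big)u(t,x)=\rho(t,x,u(t,x))\,\dot W(t,x),\qquad u(0,\cdot)=\mu,\qquad t>0,\ x\in\mathbb R^d .\tag{1.1}
$$
The centered Gaussian noise has covariance $\delta_0(t-t')f(x-x')$, where $f\neq0$ is a nonnegative and nonnegative definite tempered measure. Let $G(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ and
$$
k(r)=\int G(r,z)f(dz),\qquad \|m\|_{\mathcal H}^2=(2\pi)^{-d}\int|\widehat m(\xi)|^2\,\widehat f(d\xi).
$$
We always assume Dalang's condition [10],
$$
\int\frac{\widehat f(d\xi)}{1+|\xi|^2}<\infty,\qquad\text{equivalently}\qquad\int_0^1k(r)\,dr<\infty. \tag{1.2}
$$
Some statements use its strengthened form,
$$
\int\frac{\widehat f(d\xi)}{(1+|\xi|^2)^{1-\alpha}}<\infty\quad\text{for some }\alpha\in(0,1]. \tag{1.3}
$$

The initial datum is a nonzero nonnegative measure with $\int e^{-a|y|^2}\mu(dy)<\infty$ for every $a>0$. We write $J_0(t,\cdot)=G(t,\cdot)*\mu$.

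The coefficient may be random, provided it is predictable for the filtration of the noise. It satisfies $\rho(t,x,0)=0$ and is Lipschitz in its last argument with a deterministic constant $\Lambda$. Lower bounds will use the cone condition
$$
\rho(t,x,z)\ge \ell z\quad\text{for all }z\ge0,\text{ with }\ell>0. \tag{1.4}
$$
The case $\rho(z)=\lambda z$ is the parabolic Anderson model (PAM). In that case $\log u$ is the Hopf–Cole solution of the KPZ equation.

Chen and Huang [6] studied the regularity and positivity of densities for (1.1). Since $\rho$ degenerates at zero, their main obstacle was to bound $\mathbb P(u(t,x)\le e^{-s})$ for large $s$. Our aim is to find the true asymptotics of this probability and of the density. The point $(t,x)$ is fixed from now on.

### 1.1 The lower tail

For $s>0$ define
$$
\kappa(s)=\inf\Big\{\int_0^tk\big(r+R(r)^2\big)\,dr:\ R(0)=0,\ \int_0^t\dot R(r)^2dr\le s\Big\}.
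$$
Lemma 2.4 shows that $cs^2\le s^2/\kappa(s)\le Cs^3$ for $s\geq 1$.

**Theorem 1.1.** *Assume (1.2). There are constants $c,C>0$ with the following properties.*

*(a) For $s\ge4$,*
$$\mathbb P\big(u(t,x)\le e^{-s}J_0(t,x)\big)\le \exp\big(-c\,s^2/\kappa(s)\big).$$
*Here $c$ depends only on $f,t,\Lambda$. In particular, $u(t,x)$ has negative moments of all orders.*

*(b) Under (1.4), the same probability is at least $\exp(-C s^2/\kappa(s))$ for $s\ge4$.*

*(c) Under (1.3), for every compact $K\subset\mathbb R^d$ there is $c_K>0$ such that, for large $s$,*
$$\mathbb P\Big(\inf_{y\in K}u(t,y)\le e^{-s}\Big)\le \exp\big(-c_Ks^2/\kappa(s)\big).$$

The proof is in Section 3.2.

The exact rate is a variational problem over random paths. Let $\mathsf P_{t,x}$ be the law of the path $(\omega_r)_{0\le r\le t}$ obtained as follows: draw $\omega_0$ from $G(t,x-y)\mu(dy)/J_0(t,x)$, and join it to $\omega_t=x$ by a Brownian bridge. For a probability measure $\nu$ on paths with time marginals $\nu_r$, let $\operatorname{Ent}(\nu)$ be its relative entropy with respect to $\mathsf P_{t,x}$. Put
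$$
\mathcal Q(\nu)=\int_0^t\|\nu_r\|_{\mathcal H}^2\,dr,\qquad
I(s)=\sup_\nu\frac{(s-\operatorname{Ent}(\nu))_+^2}{2\,\mathcal Q(\nu)}. \tag{1.5}
$$

**Theorem 1.2.** *Assume (1.3) and $\widehat f(\{0\})=0$. Let $\rho=\rho(z)$ be deterministic and satisfy (1.4), and suppose that $\lambda=\lim_{z\downarrow0}\rho(z)/z$ exists. Then*
$$
\log\mathbb P\big(u(t,x)\le e^{-s}\big)\sim-\frac{I(s)}{\lambda^2}\qquad\text{as }s\to\infty .
$$

The proof is in Section 3.4. The condition $\widehat f(\{0\})=0$ is equivalent to $k(\infty)=0$. It says that the noise has no spatially constant component.

The rate can be evaluated in the standard cases. Set
$$
\mathcal A(R)=\inf\Big\{\|m\|_{\mathcal H}^2:\ m\text{ a probability measure},\ \int|y|^2m(dy)\le R^2\Big\}.
$$

**Theorem 1.3.** *Let $\mu$ be Lebesgue measure, in which case put $n=1$, or a Dirac mass, in which case put $n=2$.*

*(a) If $f$ is homogeneous of degree $-\beta$ with $0<\beta<2$, then*
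$$
I(s)\sim\frac{4(2-\beta)}{n^\beta A\,t}\Big(\frac{2(2-\beta)t}{c_\beta^2}\Big)^{\beta/2}\Big(\frac{s}{4+\beta}\Big)^{2+\beta/2},
\qquad A=\mathcal A(1),\quad c_\beta=\frac{\sqrt\pi\,\Gamma(\frac1\beta+\frac12)}{\Gamma(\frac1\beta)} .
$$

*(b) If $F=f(\mathbb R^d)<\infty$ and (1.3) holds, then*
$$
I(s)\sim\frac{8\sqrt2}{15\pi\, nF\sqrt t}\,s^{5/2}\quad(d=1),\qquad
I(s)\sim\frac{4\pi}{3n^2F}\,\frac{s^3}{(\log s)^2}\quad(d=2).
$$
*For $d\ge3$ we have $I(s)\asymp s^3$, and $I(s)/s^3$ converges when $n=1$.*

The proof is in Section 3.5.

**Example 1.4.**

1. Part (a) covers the Riesz kernel $|x|^{-\beta}$ with $\beta<2\wedge d$. It also covers the fractional kernel $\prod_j|x_j|^{2H_j-2}$ with $H_j\in(1/2,1)$ and $\beta=2d-2\sum_jH_j<2$.
2. Part (b) covers space-time white noise in $d=1$, and the Bessel kernels that satisfy (1.3).
3. For the flat KPZ equation in $2+1$ dimensions with smooth short-range noise and any coupling constant $\lambda>0$,
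$$\log\mathbb P(\log u(t,x)\le -s)\sim-\frac{4\pi}{3\lambda^2F}\,\frac{s^3}{(\log s)^2}\qquad\text{for every fixed }t>0.$$

We now compare these theorems with earlier work. For nonlinear $\rho$ and white noise, Mueller and Nualart [20] obtained upper bounds with any exponent below $3/2$. Conus, Joseph and Khoshnevisan [7] and Chen, Hu and Nualart [4] reached $3/2$ with a logarithmic factor. On $\mathbb R^d$, Chen and Huang obtained the exponent $1+\alpha\le2$ under (1.3); see [5] and [6, Theorem 1.8]. Theorem 1.1 replaces these bounds by the correct order, which is $s^{5/2}$ for white noise. The logarithmic gain stated in [6] cannot hold for all $f$ when $\alpha=1$, because $f\equiv1$ gives a lognormal solution. We do not use that bound.

For the PAM, $\log u$ is a convex function of the noise. This gives upper bounds $e^{-cs^2}$; see Moreno Flores [19], Hu and Lê [13], and Liu and Xie [16]. To our knowledge, exact fixed-time asymptotics were known only for the linear equation with $d=1$ and white noise. Corwin and Ghosal [8] and Cafasso and Claeys [3] treated Dirac data through exact formulas. Corwin and Ghosal [9] deduced upper bounds for general data. Pu [22] recently found the constant for flat data, deriving the upper bound from [8]. Theorems 1.2 and 1.3 recover both constants without those formulas.

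In physics, these tails are predicted by the optimal fluctuation method; see Kolokolov and Korshunov [14] and Meerson, Katzav and Vilenkin [17]. The cubic tail for $d>2$ is derived for weak noise by Meerson, Sasorov and Vilenkin [18], and [14] anticipates logarithmic factors for $d=2$. Lin and Tsai [15] justified the method for $d=1$ in the short-time limit. Problem (1.5) is the convex dual of the optimal fluctuation problem (Lemma 2.5). Theorem 1.2 thus justifies the method for the lower tail at fixed time and fixed noise strength, in every dimension.

The main new step is Proposition 3.1, which turns any random path into an upper bound for the tail. It uses the drift representation of a change of measure due to Föllmer [12]; see also Boué and Dupuis [2]. It needs no convexity in the noise, so it applies to nonlinear equations. The idea that paths can spread out to avoid an unfavorable environment appears in other forms in Ben-Ari [1] and Nakashima [21]. Our lower bounds start from a Cameron–Martin shift and a first moment estimate, as in [22].

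### 1.2 The density

Theorem 1.12 of [6] gives positivity of the density in the interior of the support, but does not identify the support. For the PAM, Hu and Lê [13] gave an upper bound for the density near zero. For one-point laws we identify the support and find the behavior at zero.

**Theorem 1.5.** *Assume (1.2) and (1.4). Let $\rho=\rho(z)$ be deterministic and $C^2$, with $\rho'$ and $\rho''$ bounded.*

*(a) The variable $u(t,x)$ has a continuous density $p$, and $p(y)>0$ if and only if $y>0$.*

*(b) If also (1.3) holds and $\widehat f(\{0\})=0$, then $\log p(e^{-s})\sim-I(s)/\rho'(0)^2$ as $s\to\infty$.*

The proof is in Section 4.

### 1.3 Outline and notation

Section 2 reduces the problem to smooth noise and studies $I$. Section 3 treats the tail and Section 4 the density.

We use $\mathbb P,\mathbb E$ for the noise and $\mathsf P,\mathsf E$ for auxiliary paths, which are independent of it. For a random path $Y$, the symbols $\operatorname{Ent}(Y)$ and $\mathcal Q(Y)$ refer to its law. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, $\mathcal H$ for the Hilbert space of the norm $\|\cdot\|_{\mathcal H}$, and $\|h\|$ for the norm of $L^2([0,t];\mathcal H)$. Constants $c,C$ never depend on $s$ or on the smoothing parameter $\varepsilon$.

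## 2 Some preliminaries

### 2.1 The correlation function and the path measure

The norm $\|\cdot\|_{\mathcal H}$ does not increase under convolution with a probability measure. Since $f\ge0$, it is also monotone on nonnegative measures. The function $k$ is nonincreasing, and
$$
0<f*G(r,\cdot)\le k(r),\qquad\|G(r,\cdot)\|^2_{\mathcal H}=k(2r),\qquad k(\theta r)\le\theta^{-d/2}k(r)\quad(0<\theta\le1). \tag{2.1}
$$
Under (1.3), $k(r)\le Cr^{\alpha-1}$ for $r\le t$.

A standard bridge on $[0,t]$ has variance $\sigma_r=r(t-r)/t\ge\frac12\min(r,t-r)$ in each coordinate. Under $\mathsf P_{t,x}$, the point $\omega_r$ has density $G(t-r,x-y)J_0(r,y)/J_0(t,x)$. This is a mixture of Gaussians of variance $\sigma_r$. Given the path on $[r,t]$, the path on $[0,r]$ has law $\mathsf P_{r,\omega_r}$.

The assumption on $\mu$ gives, for every $a>0$, all $r\le t$ and some $c>0$,
$$
J_0(r,y)\le C_a\,r^{-d/2}e^{a|y|^2},\qquad \mathsf E_{t,x}\exp\big(c\sup\nolimits_r|\omega_r|^2\big)<\infty. \tag{2.2}
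$$
For the first bound, use $e^{-|y-z|^2/2r}\le e^{a|y|^2-a|z|^2/2}$, which holds for $a\le1/(2t)$.

### 2.2 Smoothing the noise

For $0<\varepsilon\le1$ let $W^\varepsilon=G(\varepsilon,\cdot)*W$. Its spatial covariance $f_\varepsilon=G(2\varepsilon,\cdot)*f$ is bounded, continuous and positive. Put
$$
\|m\|_\varepsilon^2=\iint f_\varepsilon(y-y')\,m(dy)\,m(dy')\le\|m\|^2_{\mathcal H},\qquad Q(\omega,\omega')=\int_0^tf_\varepsilon(\omega_r-\omega'_r)\,dr .
$$
We regard $W$ as a cylindrical Brownian motion in $\mathcal H$. Adding a drift $h$ to $W$ adds to $\dot W^\varepsilon$ the *potential* $\psi(r,y)=\langle h_r,G(\varepsilon,y-\cdot)\rangle_{\mathcal H}$. For every finite measure $m\ge0$,
$$
\int|\psi(r,y)|\,m(dy)\le\|h_r\|_{\mathcal H}\,\|\operatorname{sgn}(\psi)\,m\|_\varepsilon\le\|h_r\|_{\mathcal H}\,\|m\|_\varepsilon . \tag{2.3}
$$

**Lemma 2.1.** *(1) For every $a>0$, every Brownian bridge $B$ on an interval of length at most $t$, and every deterministic path $\phi$,*
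$$\mathsf E\exp\Big(a\int f_\varepsilon(B_r+\phi_r)\,dr\Big)\le C_a .$$

*(2) Let $\psi$ be the potential of a deterministic $h$. If $r_0\le t/2$ and $a\|h\|(\int_0^{r_0}k)^{1/2}\le\frac12$, then*
$$\mathsf E_{t,x}\exp\Big(a\int_0^{r_0}|\psi(r,\omega_r)|\,dr\Big)\le2 .$$

*Proof.* Let $r<r'$ lie in the first half of the interval. Given its past up to time $r$, the bridge at time $r'$ is Gaussian with variance at least $(r'-r)/2$. So the conditional mean of $f_\varepsilon(B_{r'}+\phi_{r'})$ is at most $k((r'-r)/2)$. By (2.3), that of $|\psi(r',\omega_{r'})|$ is at most $\|h_{r'}\|_{\mathcal H}k(r'-r)^{1/2}$.

Khas'minskii's lemma states that a nonnegative additive functional has exponential moment at most $2$ if its conditional expected remainders are at most $\frac12$. This gives (2).

For (1), apply the same lemma on finitely many short subintervals of the first half, using (1.2). Treat the second half by time reversal, and combine the halves by the Cauchy–Schwarz inequality. ∎

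In particular, let $Y,Y'$ be independent bridges plus deterministic paths. Conditioning on $Y'$ and $Y_r$ splits $Y$ into two independent bridges. Hence
$$
\mathsf E\big[e^{aQ(Y,Y')}\,\big|\,Y_r-Y'_r\big]\le C_a\qquad\text{for all }r. \tag{2.4}
$$

Next let $J$ solve the heat equation on $(0,t]$ from a nonzero nonnegative measure. For a predictable field $X$, put $N(r)=\sup_y\|X(r,y)\|_p/J(r,y)$, with $p\ge2$. The probability density $G(r-r',y-\cdot)J(r',\cdot)/J(r,y)$ has squared $\mathcal H$-norm at most $\tilde k(r,r')=k(r')+k(r-r')$.

Consider the heat convolutions of $X\dot W^\varepsilon$ (or $X\dot W$) and of $X\psi$, where $h$ is deterministic. By the Burkholder and Minkowski inequalities, their $L^p$ norms divided by $J(r,y)$ are at most, respectively,
$$
2\sqrt p\,\Big(\int_0^r\tilde k(r,r')N(r')^2dr'\Big)^{1/2}\quad\text{and}\quad\int_0^r\|h_{r'}\|_{\mathcal H}\,\tilde k(r,r')^{1/2}N(r')\,dr'. \tag{2.5}
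$$

**Lemma 2.2.** *Suppose that $N\ge0$ is bounded, and that $N(r)$ is at most $a$ plus $\Lambda$ times the sum of the two terms in (2.5). Then $N\le C_{p,\eta}\,a\,e^{\eta\|h\|^2}$ for every $\eta>0$.*

*Proof.* Let $N^*=\sup_rN(r)\exp(-\vartheta r-\eta\int_0^r\|h_{r'}\|^2_{\mathcal H}dr')$. Since $k$ is nonincreasing,
$$\int_0^r\tilde k(r,r')e^{-2\vartheta(r-r')}dr'\le\gamma_\vartheta:=2\int_0^tk(z)e^{-2\vartheta z}dz .$$
The Cauchy–Schwarz inequality gives $N^*\le a+\Lambda(2\sqrt p+(2\eta)^{-1/2})\gamma_\vartheta^{1/2}N^*$. Finally, $\gamma_\vartheta\to0$ as $\vartheta\to\infty$. ∎

Let $u^\varepsilon$ solve (1.1) with noise $W^\varepsilon$. Picard iteration in the weighted norm above gives unique mild solutions $u$ and $u^\varepsilon$, with $L^p$ norms at most $C_pJ_0$. Moreover,
$$
u^\varepsilon(t,x)\to u(t,x)\quad\text{in }L^2 . \tag{2.6}
$$

Indeed, convolution with $G(\varepsilon,\cdot)$ is a contraction of $\mathcal H$ that tends strongly to the identity. So replacing $W$ by $W^\varepsilon$ in the stochastic convolution of $\rho(u)$ makes an error that tends to $0$ in $L^2$. By Fatou's lemma, the bounded function $N(r)=\sup_y\limsup_{\varepsilon\to0}\|(u^\varepsilon-u)(r,y)\|_2/J_0(r,y)$ satisfies Lemma 2.2 with $a=0$. Thus $N=0$.

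We shall prove estimates for $u^\varepsilon$ that are uniform in $\varepsilon$, and then apply (2.6).

### 2.3 A Feynman–Kac formula

Let $H$ be a predictable field with $|H|\le\Lambda$. For a fixed path $\omega$, let $\mathcal E_r(\omega)$ be the stochastic exponential of $\int_0^rH(r',\omega_{r'})W^\varepsilon(dr',\omega_{r'})$. It has mean one. The covariation of two such integrals is at most $\Lambda^2Q(\omega,\omega')$, because $f_\varepsilon\ge0$. Therefore
$$
\mathbb E\prod_i\mathcal E_{r_i}(\omega^i)\le\exp\Big(\Lambda^2\sum_{i<j}\int_0^{r_i\wedge r_j}f_\varepsilon(\omega^i_r-\omega^j_r)\,dr\Big). \tag{2.7}
$$

**Lemma 2.3.** *Let $V,S$ be predictable, with $|V(r,y)|\le\chi_r$ and $|S(r,y)|\le\chi_r|X(r,y)|$. Suppose that $\int_0^t\chi_r^2dr$ is bounded and that $\|X\|_p\le C_pJ_0$ for all $p$. For $\delta\ge0$, the solution of*
$$\partial_rw=\tfrac12\Delta w+Hw\dot W^\varepsilon+Vw+S,\qquad w(0)=\delta\mu,$$
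*is given by*
$$
\frac{w(t,x)}{J_0(t,x)}=\mathsf E_{t,x}\Big[\delta Z_t+\int_0^t\frac{Z_t}{Z_r}\,\frac{S}{J_0}(r,\omega_r)\,dr\Big],\qquad Z_r=\mathcal E_r(\omega)\,e^{\int_0^rV(r',\omega_{r'})dr'} .
$$

*Proof.* Call the expression in brackets $\xi_t(\omega)$. By Itô's formula, $d\xi=\xi\,(H\,dW^\varepsilon+V\,dr)+(S/J_0)\,dr$ along $\omega$, and $\xi_0=\delta$.

Average over $\omega$, conditioning the integrand at time $r$ on $\omega_r$. The Markov property in Section 2.1 turns the result into the mild equation for $w$. Since $f_\varepsilon$ is bounded, all moments needed for the stochastic Fubini theorem are finite. Uniqueness in the class $\|w\|_2\le CJ_0$ follows from the Cauchy–Schwarz inequality in time and Gronwall's lemma. ∎

Taking $H=\rho(u^\varepsilon)/u^\varepsilon$, with the convention $0/0=0$, shows that $u^\varepsilon>0$.

### 2.4 Entropy

We use the transport inequality of Talagrand [23], in the Wiener space form of Feyel and Üstünel [11]. It states the following. If the law of $X$ has relative entropy $a$ with respect to Brownian motion or Brownian bridge, then $X$ can be coupled with that process $B$ so that $g=X-B$ lies in the Cameron–Martin space and $\frac12\mathsf E\int|\dot g|^2\le a$.

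Let $l_y$ be the line segment from $(0,y)$ to $(t,x)$. Let $\operatorname{Ent}_0(y)$ be the entropy of a random point $y$ relative to the law of $\omega_0$. Apply the transport inequality conditionally on the starting point, choosing the couplings measurably. By the chain rule for entropy, every $X$ with $\operatorname{Ent}(X)<\infty$ can be written as
$$
X=l_y+g+B,\qquad \operatorname{Ent}_0(y)+\tfrac12\mathsf E\int_0^t|\dot g|^2\le\operatorname{Ent}(X), \tag{2.8}
$$
where $B$ is a standard bridge and $g_0=g_t=0$.

Conversely, let $g$ vanish at both ends, and let $\widetilde B$ be a standard bridge independent of $(y,g)$. Convexity of entropy and the Cameron–Martin formula give
$$
\operatorname{Ent}(l_y+g+\widetilde B)\le\operatorname{Ent}_0(y)+\tfrac12\mathsf E\int_0^t|\dot g|^2 . \tag{2.9}
$$
Finally, (2.2) and the entropy inequality give
$$
\mathsf E\sup\nolimits_r|X_r|^2\le C(1+\operatorname{Ent}(X)). \tag{2.10}
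$$

### 2.5 Properties of the rate function

Put $b(s)=\sqrt{2I(s)}$ and $q(a)=\inf\{\mathcal Q(\nu):\operatorname{Ent}(\nu)\le a\}$. Then
$$
I(s)=\sup_{0\le a\le s}\frac{(s-a)^2}{2q(a)}. \tag{2.11}
$$

**Lemma 2.4.** *For $a\ge1$, $s\ge2$ and $0<\eta\le1$:*

*(1) $c/a\le\kappa(a)\le C$;*

*(2) $q(a)\asymp\kappa(a)$ and $I(s)\asymp s^2/\kappa(s)$;*

*(3) $b(s)\le b((1+\eta)s)\le(1+C\eta)\,b(s)$.*

*Proof.* (1) Replacing $R(r)$ by $R(\theta r)$ shows that $\kappa(\theta a)\le\kappa(a)/\theta$ for $0<\theta\le1$. Also $\kappa(1)\ge tk(2t)$ and $\kappa\le\int_0^tk$.

(2) Let $R$ nearly attain $\kappa(a/d)$. Let $\omega$ have law $\mathsf P_{t,x}$, let $N$ be an independent standard normal vector, and set
$$
Y_r=\omega_r+R(r\wedge(t-r))\,N . \tag{2.12}
$$
By (2.9), $\operatorname{Ent}(Y)\le a$. By (2.1), $\mathcal Q(Y)\le2\int_0^{t/2}k(r+R(r)^2)\,dr\le C\kappa(a)$.

Conversely, let $\operatorname{Ent}(X)\le a$. By (2.8) and (2.10), $X_{t-r}=x+\phi_r+B_{t-r}$ with $\phi_0=0$ and $\mathsf E\int|\dot\phi|^2\le Ca$. The function $R(r)=(\mathsf E|\phi_r|^2)^{1/2}$ satisfies $\int\dot R^2\le Ca$.

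The law $m$ of $X_{t-r}-x$ gives mass at least $\frac12$ to $\{|y|^2\le v\}$, where $v=4dr+4R(r)^2$. Hence $m*G(v,\cdot)\ge cG(v/2,\cdot)$, and $\|m\|_{\mathcal H}^2\ge ck(v)$. By (2.1), $\mathcal Q(X)\ge c\kappa(Ca)\ge c\kappa(a)$. The estimate for $I$ now follows from (2.11).

(3) The function $b$ is nondecreasing and convex by (1.5), and $b(2s)\le Cb(s)$ by (2). So $b((1+\eta)s)\le(1-\eta)b(s)+\eta b(2s)\le(1+C\eta)b(s)$. ∎

**Lemma 2.5.** *Let $s>0$. For all small $\varepsilon$ there is a deterministic $h$ with $\|h\|=b(s)$ whose potential $\psi$ is nonnegative and satisfies*
$$\mathsf E_{t,x}\,e^{-\Psi_t}\le e^{1-s},\qquad\text{where }\Psi_r=\int_0^r\psi(r',\omega_{r'})\,dr' .$$

*Proof.* Write $b=b(s)$ and $\mathcal Q_\varepsilon(\nu)=\int_0^t\|\nu_r\|_\varepsilon^2dr$. By (1.5), $\operatorname{Ent}+b\sqrt{\mathcal Q}\ge s$.

The functionals $\mathcal Q_\varepsilon$ are positive and weakly continuous, and they increase to $\mathcal Q$ as $\varepsilon\downarrow0$. Sublevel sets of $\operatorname{Ent}$ are weakly compact. Hence $\operatorname{Ent}+b\sqrt{\mathcal Q_\varepsilon}$ has a minimizer $\nu^*$, and the minimum is at least $s-1$ for small $\varepsilon$.

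Take $h_r=b\,G(\varepsilon,\cdot)*\nu_r^*/\sqrt{\mathcal Q_\varepsilon(\nu^*)}$. Then $\|h\|=b$, and $\psi(r,\cdot)=b\,f_\varepsilon*\nu^*_r/\sqrt{\mathcal Q_\varepsilon(\nu^*)}$ is bounded and nonnegative. Differentiate along the segment from $\nu^*$ to any $\nu$, using the convexity of $\operatorname{Ent}$. This gives
$$\operatorname{Ent}(\nu)+\int\Psi_t\,d\nu\ \ge\ \operatorname{Ent}(\nu^*)+b\sqrt{\mathcal Q_\varepsilon(\nu^*)}\ \ge\ s-1 .$$
For $\nu$ proportional to $e^{-\Psi_t}\mathsf P_{t,x}$, the left side equals $-\log\mathsf E_{t,x}e^{-\Psi_t}$. ∎

## 3 The lower tail

### 3.1 An upper bound from a random path

Let $\lambda_1,c_1\ge0$ be constants such that
$$
\rho(r,y,z)^2\le z^2(\lambda_1^2+c_1z)\qquad\text{for }z\ge0. \tag{3.1}
$$
The choice $\lambda_1=\Lambda$, $c_1=0$ is always possible.

**Proposition 3.1.** *Let $Y$ be a random path of finite entropy, and let $\Gamma$ be an event of positive probability on the same space. Let $(Y',\Gamma')$ be an independent copy. For $s>0$ and $0<\delta\le1$, let $A=\{u^\varepsilon(t,x)\le\delta e^{-s}J_0(t,x)\}$. If $\mathbb P(A)>0$, then*
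$$
s\,\mathsf P(\Gamma)\le1+\operatorname{Ent}(Y)+\Big(2\,\mathcal O\,\log\frac1{\mathbb P(A)}\Big)^{1/2},
$$
*where*
$$
\mathcal O=\mathsf E\Big[\mathbf 1_{\Gamma}\mathbf 1_{\Gamma'}\,e^{\Lambda^2Q(Y,Y')}\int_0^tf_\varepsilon(Y_r-Y'_r)\min\big\{\Lambda^2,\ \lambda_1^2+Cc_1\delta J_0(r,Y_r)\big\}\,dr\Big].
$$

*Proof.* **Step 1. A drift that makes $A$ typical.** For $\eta>0$, consider the martingale
$$D_r=\frac{\mathbb P(A\mid\mathcal F_r)+\eta}{\mathbb P(A)+\eta}.$$
It is bounded away from zero, and bounded above by $1/\mathbb P(A)$. By the martingale representation theorem, it is the stochastic exponential of $\int\langle h_r,dW_r\rangle$ for a predictable $h$.

Let $\tau$ be the first time at which $\int_0^r\|h_{r'}\|_{\mathcal H}^2dr'=j$, or $t$ if there is none. Set $h=0$ after $\tau$, and put $\widehat{\mathbb P}=D_\tau\mathbb P$. By Girsanov's theorem, $\widehat W=W-\int h\,dr$ is a noise of the same type under $\widehat{\mathbb P}$, in the same filtration. Also
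$$
\widehat{\mathbb E}\|h\|^2=2\,\widehat{\mathbb E}\log D_\tau\le2\log\frac1{\mathbb P(A)}. \tag{3.2}
$$
Letting $j\to\infty$ and then $\eta\to0$ makes $\widehat{\mathbb P}(A)$ tend to $1$.

**Step 2. A smaller solution.** Let $\psi$ be the potential of $h$. Under $\widehat{\mathbb P}$, the field $u^\varepsilon$ solves the equation with noise $\widehat W^\varepsilon$ and drift $\rho(u^\varepsilon)\psi$. Let $v$ solve the equation with the same noise, drift $-|\rho(v)\psi|$ and initial datum $\delta\mu$. It exists by Picard iteration, because $\int_0^t\sup_y\psi^2\,dr\le jk(2\varepsilon)$.

The difference $u^\varepsilon-v$ solves a linear equation whose coefficients are built from difference quotients of $\rho$. Its initial datum is $(1-\delta)\mu\geq 0$ and its source is $\rho(v)\psi+|\rho(v)\psi|\ge0$. So $u^\varepsilon\ge v$ by Lemma 2.3.

Now form $\mathcal E$ from $H=\rho(v)/v$ and $\widehat W$. The same lemma gives $v>0$ and
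$$
v(r,y)=\delta J_0(r,y)\,\mathsf E_{r,y}\big[\mathcal E_r(\omega)e^{-T_r(\omega)}\big],\qquad T_r(\omega)=\int_0^r|H\psi|(r',\omega_{r'})\,dr' . \tag{3.3}
$$

**Step 3. Jensen's inequality.** Let $e^{\mathcal L}$ be the density of the law of $Y$ with respect to $\mathsf P_{t,x}$. Put $M=\mathsf E[\mathbf 1_\Gamma\mathcal E_t(Y)]$. On $A$, formula (3.3) gives
$$
e^{-s}\ge\mathsf E\big[\mathbf 1_\Gamma\mathcal E_t(Y)e^{-\mathcal L(Y)-T_t(Y)}\big]\ge M\exp\Big(-\frac1M\,\mathsf E\big[\mathbf 1_\Gamma\mathcal E_t(Y)(\mathcal L+T_t)(Y)\big]\Big).
$$
Define the random measure $m_r(dy)=\mathsf E[\mathbf 1_\Gamma\mathcal E_t(Y)|H(r,Y_r)|;\,Y_r\in dy]$. Take logarithms, multiply by $M$, and use $-M\log M\le1/e$ and (2.3). We obtain
$$
sM\mathbf 1_A\le\frac1e+\mathsf E\big[\mathcal E_t(Y)\mathcal L_+(Y)\big]+\|h\|\Big(\int_0^t\|m_r\|_\varepsilon^2\,dr\Big)^{1/2}. \tag{3.4}
$$

**Step 4. Averaging over the noise.** We have $\widehat{\mathbb E}M=\mathsf P(\Gamma)$, and $\widehat{\mathbb E}M^2\le e^{\Lambda^2tk(2\varepsilon)}$ by (2.7). Hence $\widehat{\mathbb E}[M\mathbf 1_A]\to\mathsf P(\Gamma)$ in the limit of Step 1. The second term on the right of (3.4) has mean $\mathsf E\,\mathcal L_+(Y)\le\operatorname{Ent}(Y)+1/e$.

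For the last term, use $2|HH'|\le H^2+H'^2$ and symmetry:
$$
\widehat{\mathbb E}\|m_r\|^2_\varepsilon\le\mathsf E\Big[\mathbf 1_\Gamma\mathbf 1_{\Gamma'}f_\varepsilon(Y_r-Y'_r)\ \widehat{\mathbb E}\big[\mathcal E_t(Y)\mathcal E_t(Y')H(r,Y_r)^2\big]\Big].
$$
Here $H^2\le\Lambda^2$, and also $H^2\le\lambda_1^2+c_1v$ by (3.1). For fixed $Y,Y'$, apply (3.3), then (2.7) with three paths, and then Lemma 2.1(1) to the third path. This gives
$$\widehat{\mathbb E}\big[\mathcal E_t(Y)\mathcal E_t(Y')\,v(r,Y_r)\big]\le C\delta J_0(r,Y_r)\,e^{\Lambda^2Q(Y,Y')} .$$
Together with (2.7) for two paths, it follows that $\widehat{\mathbb E}\int_0^t\|m_r\|_\varepsilon^2dr\le\mathcal O$. The Cauchy–Schwarz inequality and (3.2) complete the proof. ∎

Take $Y$ with law $\mathsf P_{t,x}$, take $\Gamma$ to be the whole space, and let $\delta=1$. Then $\mathcal O\le C$ by (2.4), so
$$
\mathbb P\big(u^\varepsilon(t,x)\le e^{-s}J_0(t,x)\big)\le e^{-c(s-1)^2},\qquad s\ge1. \tag{3.5}
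$$
The constant depends only on $f$, $\Lambda$ and an upper bound for $t$.

### 3.2 The order of the tail (Proof of Theorem 1.1)

(a) Apply Proposition 3.1 at level $s-1$, with $\delta=1$, with $\Gamma$ the whole space, and with the path (2.12) for $a=s/4$. Condition on the starting points and the normal vectors. By (2.4), $\mathcal O\le C\mathcal Q(Y)\le C\kappa(s)$. Since $s-2-s/4\ge s/4$, we get
$$\mathbb P\big(u^\varepsilon(t,x)\le e^{1-s}J_0(t,x)\big)\le e^{-cs^2/\kappa(s)} .$$
Now use (2.6).

(b) Let $h$ be given by Lemma 2.5 at level $s+2$. Let $\widehat{\mathbb P}$ be the measure under which $W$ has drift $-h/\ell$. Lemma 2.3 with $H=\rho(u^\varepsilon)/u^\varepsilon\ge\ell$ gives
$$\widehat{\mathbb E}\,u^\varepsilon(t,x)\le J_0(t,x)\,\mathsf E_{t,x}e^{-\Psi_t}\le e^{-s-1}J_0(t,x).$$
So $A=\{u^\varepsilon(t,x)\le e^{-s}J_0(t,x)\}$ satisfies $\widehat{\mathbb P}(A)\ge\frac12$.

For a deterministic drift of norm $a$, the Neyman–Pearson lemma shows that
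$$
\widehat{\mathbb P}(A)\ge\tfrac12\quad\Longrightarrow\quad\mathbb P(A)\ge\frac1{\sqrt{2\pi}}\int_a^\infty e^{-z^2/2}dz . \tag{3.6}
$$
Here $a=b(s+2)/\ell$. Let $\varepsilon\to0$ and apply Lemma 2.4.

(c) Under (1.3) we may take $\vartheta=Cp^{1/\alpha}$ in the proof of Lemma 2.2. Thus $\|u\|_p\le Ce^{Cp^{1/\alpha}}J_0$. We also have $J_0(r,\cdot)\le2^{d/2}J_0(2r,\cdot)$ and
$$|G(r,y)-G(r,y')|\le Cr^{-\alpha/4}|y-y'|^{\alpha/2}\big(G(2r,y)+G(2r,y')\big).$$
As in (2.5), these give $\|u(t,y)-u(t,y')\|_p\le Ce^{Cp^{1/\alpha}}|y-y'|^{\alpha/2}$ on a cube containing $K$.

Let $X$ be the Hölder seminorm of order $\alpha/4$ of $u(t,\cdot)$ on that cube. Kolmogorov's chaining argument gives $\|X\|_p\le Ce^{Cp^{1/\alpha}}$ for large $p$. Optimizing in $p$ yields $\mathbb P(X>e^L)\le e^{-cL^{1+\alpha}}$ for large $L$.

Put $T=s^2/\kappa(s)$ and $L=T^{1/(1+\alpha/2)}$. Then $s\ll L\ll T\ll L^{1+\alpha}$. On $\{X\le e^L\}$, the infimum over the cube is within $e^{-s}$ of the minimum over a grid of $e^{CL}$ points. By (a), the probability in (c) is at most $e^{CL-cT}+e^{-cL^{1+\alpha}}$. ∎

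### 3.3 Regularization of the random path

To obtain the exact constant we must remove the factor $e^{\Lambda^2Q}$ from $\mathcal O$. We do this by modifying a nearly optimal path at negligible cost. In Sections 3.3 and 3.4 the hypotheses of Theorem 1.2 hold, and $r_0=s^{-4/\alpha}$. Thus $\int_0^{r_0}k\le Cs^{-4}$.

**Lemma 3.2.** *Let $0<\eta<1$, and let $s$ be large enough depending on $\eta$. For every $\nu$ with $\operatorname{Ent}(\nu)\le s$ there are a random path $Y$ and an event $\Gamma_1$ such that*
$$\operatorname{Ent}(Y)\le\operatorname{Ent}(\nu)+\eta s,\qquad \mathsf P(\Gamma_1)\ge1-\eta,$$
*and, for all $\varepsilon$,*
$$
\mathsf E\big[\mathbf 1_{\Gamma_1}\mathbf 1_{\Gamma_1'}e^{\Lambda^2Q(Y,Y')}f_\varepsilon(Y_r-Y_r')\big]\le
\begin{cases}(1+\eta)\|\nu_r\|^2_{\mathcal H},& r_0\le r\le t-r_0,\\ 2k(2\sigma_r),&0<r<t.\end{cases}
$$

*Proof.* Choose $\eta_1>0$ with $(1+\eta_1)^{d+1}e^{\eta_1}\le1+\eta$. Let $X=l_y+g+B$ have law $\nu$, as in (2.8).

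**Step 1. Construction.** Partition $[r_0,t-r_0]$ so that each interval has length at most $s^{-1/4}\sigma_r$ for all $r$ in it. Together with the two end intervals, this needs only $j\le Cs^{1/4}\log s$ intervals. Let $B^c$ be the piecewise linear interpolation of $B$ on this partition. Then $\mathsf E\int|\dot B^c|^2\le dj$.

On each interval, $B-B^c$ is a Brownian bridge. Therefore the event
$$\Gamma_1=\{|B_r-B_r^c|^2\le\eta_1^2\sigma_r\text{ for }r_0\le r\le t-r_0\}$$
fails with probability at most $2dj\exp(-2\eta_1^2s^{1/4}/d)$, which tends to $0$.

Take a new standard bridge $\widetilde B$ and new standard normal vectors $N_1,N_2$, independent of each other and of $(X,B)$. Set
$$
\zeta_r=L\sigma_r(N_1+rN_2),\qquad Y=l_y+g+B^c+\zeta+\widetilde B=X-(B-B^c)+\zeta+\widetilde B .
$$
The constant $L$ is fixed in Step 3 and does not depend on $s$ or $\nu$. By (2.8), (2.9) and the triangle inequality, for large $s$,
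$$\operatorname{Ent}(Y)\le\operatorname{Ent}(\nu)+C\sqrt{s(j+L^2)}+C(j+L^2)\le\operatorname{Ent}(\nu)+\eta s .$$

**Step 2. The marginals.** We have $|y|^2\le(1+\eta_1)|y-z|^2+(1+1/\eta_1)|z|^2$. So, for $|z|^2\le\eta_1^2\sigma$,
$$G(\sigma,y-z)\le(1+\eta_1)^{d/2}e^{\eta_1/2}\,G((1+\eta_1)\sigma,y).$$
Apply this to the density of $\widetilde B_r$, for $r_0\le r\le t-r_0$. It shows that $\mathsf P(\Gamma_1;Y_r\in\cdot)$ is at most $(1+\eta_1)^{d/2}e^{\eta_1/2}$ times the convolution of $\nu_r$ with a Gaussian. Consequently,
$$
\mathsf E\big[\mathbf 1_{\Gamma_1}\mathbf 1_{\Gamma_1'}f_\varepsilon(Y_r-Y'_r)\big]\le(1+\eta_1)^de^{\eta_1}\|\nu_r\|_{\mathcal H}^2 . \tag{3.7}
$$
For every $r$, the left side is also at most $k(2\sigma_r)$, by (2.1).

**Step 3. The exponential factor.** Let $\Xi=\zeta+\widetilde B-\zeta'-\widetilde B'$. Fix $r$, and let $\mathcal G$ be generated by $X,B,X',B'$ and $\Xi_r$. The integrand in (3.7) is $\mathcal G$-measurable. It therefore suffices to show that $\mathsf E[e^{\Lambda^2Q}\mid\mathcal G]\le1+\eta_1$, where $Q=Q(Y,Y')$.

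Conditioning further on $\zeta,\zeta'$ and using (2.4) gives $\mathsf E[e^{aQ}\mid\mathcal G]\le C_a$, uniformly in $L$.

Given $\mathcal G$, the variable $Y_{r'}-Y'_{r'}$ is Gaussian. Let $D=\operatorname{dist}(r',\{0,r,t\})$. The conditional variance of each coordinate is
$$
\min_\theta\operatorname{Var}(\Xi_{r'}-\theta\,\Xi_r)\ge2\operatorname{Var}(\widetilde B_{r'}\mid\widetilde B_r)+2\operatorname{Var}(\zeta_{r'}\mid\zeta_r)\ge D+cL^2D^4 .
$$
Here we used $\operatorname{Var}(\zeta_{r'}\mid\zeta_r)=L^2\sigma_{r'}^2(r-r')^2/(1+r^2)$. Hence
$$\mathsf E[Q\mid\mathcal G]\le4\int_0^tk(z+cL^2z^4)\,dz .$$
This tends to $0$ as $L\to\infty$, by dominated convergence and $k(\infty)=0$. Finally,
$$
\mathsf E[e^{\Lambda^2Q}-1\mid\mathcal G]\le\Lambda^2\,\mathsf E[Q\mid\mathcal G]^{1/2}\,\mathsf E[Qe^{2\Lambda^2Q}\mid\mathcal G]^{1/2}\le\eta_1
$$
once $L$ is large. ∎

### 3.4 Exact asymptotics (Proof of Theorem 1.2)

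For the lower bound we need the following lemma. It shows that the optimal drift acts with the coefficient $\lambda$, although the equation is nonlinear.

**Lemma 3.3.** *Let $0<\eta<1/10$. For large $s$, and all $\varepsilon$ small enough depending on $s$, there is a deterministic $\bar h$ that vanishes on $[0,r_0]$ and has $\|\bar h\|\le(1+\eta)b(s)/\lambda$, with the following property. The solution $\bar u$ of the smoothed equation with drift $-\bar h$ added to $W$ satisfies*
$$\mathbb E\,\bar u(t,x)\le e^{-(1-2\eta)s}.$$

*Proof.* Fix $\lambda_2=\lambda/(1+\eta)<\lambda_3<\lambda$, and an integer $j\ge2$ with $j\ell\ge\lambda$. Then $\rho(z)\ge\lambda_3z-Cz^j$ for $z\ge0$.

Take $h$ and $\Psi$ from Lemma 2.5, and put $\bar h=h\mathbf 1_{(r_0,t]}/\lambda_2$. Let $\varphi\ge0$ be the potential of $\bar h$, and let $\Phi_r=\int_0^r\varphi(r',\omega_{r'})\,dr'$. By Lemma 2.3, (1.4), (2.7), the Cauchy–Schwarz inequality and Lemma 2.1(1),
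$$
\mathbb E\,\bar u(r,y)^j\le CJ_0(r,y)^j\big(\mathsf E_{r,y}e^{-2\ell\Phi_r}\big)^{j/2}\le CJ_0(r,y)^j\,\mathsf E_{r,y}e^{-\lambda_3\Phi_r}. \tag{3.8}
$$

The mean $w=\mathbb E\bar u$ solves
$$\partial_rw=\tfrac12\Delta w-\lambda_3\varphi w+S,\qquad S=\varphi\,\mathbb E[\lambda_3\bar u-\rho(\bar u)]\le C\varphi\,\mathbb E\bar u^j .$$
Let $J_*=\sup_{r_0\le r\le t}J_0(r,\omega_r)$. Lemma 2.3 with $H=0$, estimate (3.8) and the Markov property give
$$
\frac{w(t,x)}{J_0(t,x)}\le\mathsf E_{t,x}\big[e^{-\lambda_3\Phi_t}(1+C\Phi_tJ_*^{j-1})\big]\le C\,\mathsf E_{t,x}\big[e^{-\Psi_t}\,e^{\Psi_{r_0}}(1+J_*^{j-1})\big].
$$
The last step uses $ze^{-\lambda_3z}\le Ce^{-\lambda_2z}$ and $\lambda_2\Phi_t=\Psi_t-\Psi_{r_0}$.

By (2.2), every moment of $J_*$ is bounded by a power of $s$. Since $\|h\|\le Cs^{3/2}$, Lemma 2.1(2) bounds any fixed moment of $e^{\Psi_{r_0}}$ by $2$ for large $s$. As $\Psi_t\ge0$, Hölder's inequality gives
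$$w(t,x)\le s^C(\mathsf E_{t,x}e^{-\Psi_t})^{1-\eta}\le s^Ce^{-(1-\eta)(s-1)}.\qquad∎$$

*Proof of Theorem 1.2.* Fix $0<\eta<1/10$.

**Step 1. Lower bound.** Lemma 3.3, Markov's inequality, (3.6) and (2.6) give
$$\log\mathbb P\big(u(t,x)\le2e^{-(1-2\eta)s}\big)\ge-(1+o(1))(1+\eta)^2I(s)/\lambda^2 .$$

**Step 2. Upper bound.** Choose $\nu$ with
$$s-\operatorname{Ent}(\nu)\ge(1-\eta)\,b(s)\sqrt{\mathcal Q(\nu)},$$
and take $Y,\Gamma_1$ from Lemma 3.2. By (2.10), there is $C_\eta$ such that $\Gamma=\Gamma_1\cap\{\sup_r|Y_r|^2\le C_\eta s\}$ has probability at least $1-2\eta$.

Take $\delta=e^{-\eta s}$ and $\lambda_1=(1+\eta)\lambda$. Then (3.1) holds for some $c_1$. Apply (2.2) with $a=\eta/(2C_\eta)$. On $\Gamma$, for $r\ge r_0$, it gives
$$\delta J_0(r,Y_r)\le Cr_0^{-d/2}e^{-\eta s/2}\to0 .$$
By Lemma 3.2, for large $s$,
$$
\mathcal O\le(1+\eta)^4\lambda^2\mathcal Q(\nu)+Cs^{-4}\le(1+\eta)^5\lambda^2\mathcal Q(\nu).
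$$
The second inequality holds because $\mathcal Q(\nu)\ge q(s)\ge c/s$.

Apply Proposition 3.1 at level $(1+5\eta)s$. For large $s$,
$$(1+5\eta)(1-2\eta)s-1-\operatorname{Ent}(Y)\ge s-\operatorname{Ent}(\nu).$$
After letting $\varepsilon\to0$, we obtain
$$
\log\mathbb P\big(u(t,x)<e^{-(1+6\eta)s}J_0(t,x)\big)\le-\frac{(1-\eta)^2}{(1+\eta)^5}\,\frac{I(s)}{\lambda^2}.
$$

By Lemma 2.4(3), the changes of level in the two steps alter $I$ by a factor $1+O(\eta)$. Let $\eta\to0$. ∎

### 3.5 Evaluation of the rate (Proof of Theorem 1.3)

By (2.11), it suffices to find the asymptotics of $q(a)$ as $a\to\infty$. Reverse time, so that $\mathsf P_{t,x}$ is a Brownian motion ($n=1$) or a Brownian bridge ($n=2$) started at $x$. Let $\mathcal R(a)$ be the set of $R\ge0$ with $R(0)=0$ and $\frac12\int_0^t\dot R^2\le a$, and with $R(t)=0$ if $n=2$.

**Step 1. Reduction to a radius.** For every random vector $\xi$ with $\mathsf E|\xi|^2\le1$,
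$$
\inf_{R\in\mathcal R(a)}\int_0^t\mathcal A\big(R(r)+\sqrt{dt}\big)\,dr\ \le\ q(a)\ \le\ \inf_{R\in\mathcal R(a)}\int_0^t\|\operatorname{Law}(R(r)\xi)\|_{\mathcal H}^2\,dr . \tag{3.9}
$$
For the left inequality, write $X=\omega+g$ by the transport inequality and take $R(r)^2=\mathsf E|g_r|^2$. For the right one, use the path $\omega+R\xi$ with $\xi$ independent of $\omega$.

If $f$ is homogeneous, then $\|\operatorname{Law}(R\xi)\|_{\mathcal H}^2=R^{-\beta}\|\operatorname{Law}(\xi)\|_{\mathcal H}^2$, and so $\mathcal A(R)=AR^{-\beta}$.

If $F<\infty$ and $\xi$ has law $m$, then
$$R^d\|\operatorname{Law}(R\xi)\|_{\mathcal H}^2=(2\pi)^{-d}\int|\widehat m(z)|^2\widehat f(z/R)\,dz\le F\int m^2 .$$
Tightness and Fatou's lemma give $\mathcal A(R)\sim FA_dR^{-d}$. Here $A_d$ is the minimum of $\int m^2$ over probability densities with second moment at most $1$. By convexity, the minimizer has the form $(c-c'|y|^2)_+$. This gives $A_1=3/(5\sqrt5)$ and $A_2=4/(9\pi)$.

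**Step 2. Homogeneous $f$, and $d=1$.** In the second case put $\beta=1$ and $A=FA_1$. Rescale $R$ by $\sqrt a$ in (3.9). The set $\mathcal R(1)$ is compact in the uniform norm, so Fatou's lemma shows that
$$q(a)\sim A\,\mathcal J(a),\qquad \mathcal J(a)=\min_{R\in\mathcal R(a)}\int_0^tR^{-\beta}dr .$$

Let $n=1$. The problem is convex. Its minimizer solves $\ddot R=-\gamma\beta R^{-\beta-1}$ with $\dot R(t)=0$, for a multiplier $\gamma>0$. With $\bar R=R(t)$, we have $\frac12\dot R^2=\gamma(R^{-\beta}-\bar R^{-\beta})$. Separate variables in this identity, integrate it in time, and integrate $R\ddot R$ by parts. These three operations give
$$
t=\frac{c_\beta\bar R^{1+\beta/2}}{\sqrt{2\gamma}},\qquad a=\gamma\mathcal J-\gamma t\bar R^{-\beta},\qquad2a=\gamma\beta\mathcal J,
$$
where $c_\beta=\int_0^1(z^{-\beta}-1)^{-1/2}dz$. Therefore
$$\mathcal J(a)=\frac{2t}{2-\beta}\Big(\frac{\beta c_\beta^2}{2(2-\beta)ta}\Big)^{\beta/2}.$$

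For $n=2$, the minimizer consists of two symmetric halves with parameters $(t/2,a/2)$. This multiplies $\mathcal J$ by $2^\beta$. The supremum in (2.11) is asymptotically attained at $a=\beta s/(4+\beta)$. This proves (a). Since $c_1=\pi/2$, it also proves the case $d=1$ of (b).

**Step 3. The case $d=2$.** Fix a small $\eta>0$. Choose $R_1\ge\sqrt{2t}$ such that $\mathcal A(R)\ge(1-\eta)FA_2R^{-2}$ for $R\ge R_1$. For $R\in\mathcal R(a)$, put $\varrho=R+R_1$.

If $\max\varrho\le a^{1/2-\eta}$, then $\int\varrho^{-2}\ge ta^{2\eta-1}$. Otherwise the Cauchy–Schwarz inequality gives
$$2a\int_0^t\varrho^{-2}\ge\Big(\int_0^t\frac{|\dot\varrho|}{\varrho}\Big)^2\ge n^2\big(\log(a^{1/2-\eta}/R_1)\big)^2 .$$
Since $\eta$ is arbitrary, $q(a)\ge(1-o(1))\,n^2FA_2(\log a)^2/(8a)$.

For the reverse bound, let $\xi$ have the minimizing density of Step 1. This density is dominated by a multiple of a Gaussian. So $\|\operatorname{Law}(R\xi)\|^2_{\mathcal H}\le Ck(R^2)\le CR^{-2(1-\alpha)}$ for $R\le1$.

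Fix $\gamma>\frac12$ with $2\gamma(1-\alpha)<1$. On $[0,t/n]$ take $R(r)=\min\{(Lr)^\gamma,(Lr)^{1/2}\}$, and reflect it if $n=2$. As $L\to\infty$, we have $\frac12\int\dot R^2\sim nL(\log L)/8$. The last integral in (3.9) is at most $(1+o(1))\,nFA_2(\log L)/L$. Thus
$$q(a)\sim\frac{n^2FA_2(\log a)^2}{8a}.$$
The supremum in (2.11) is asymptotically attained at $a=s/3$, which gives the stated constant.

**Step 4. The case $d\ge3$.** We have $k(r)\le Cr^{-3/2}$ for $r\ge1$. The choice $R(r)=\min\{(ar)^\gamma,(ar)^{2/5}\}$ shows that $\kappa(Ca)\le C/a$. By Lemma 2.4, $q(a)\asymp1/a$ and $I(s)\asymp s^3$.

Let $n=1$, take $x=0$, and let $0<\theta<1$. Given a random path $X$, put $X^\theta_r=X_{\theta r}+\sqrt{1-\theta}\,\widetilde B_r$, where $\widetilde B$ is an independent Brownian motion.

The map $X\mapsto X_{\theta\cdot}/\sqrt\theta$ preserves Wiener measure, so it does not increase entropy. The path $X^\theta$ is obtained from $X_{\theta\cdot}/\sqrt\theta$ by an Ornstein–Uhlenbeck step. By the Gaussian logarithmic Sobolev inequality, that step multiplies entropy by at most $\theta$. Also $\mathcal Q(X^\theta)\le\mathcal Q(X)/\theta$.

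Hence $q(\theta a)\le q(a)/\theta$. So $aq(a)$ increases to a limit $D\in(0,\infty)$, and $I(s)\sim2s^3/(27D)$. ∎

## 4 The density

Throughout this section the hypotheses of Theorem 1.5 hold.

### 4.1 Derivatives along a shift

**Lemma 4.1.** *Let $h$ be deterministic and vanish on $[0,r_0]$, where $0<r_0\le1$. Let $u_\theta$ solve the smoothed equation with drift $\theta h$ added to $W$. Then $\theta\mapsto u_\theta(t,x)$ is twice differentiable in every $L^p$. For $|\theta|\le1$ and $\eta>0$,*
$$\|u_\theta(t,x)\|_p+\|\partial_\theta u_\theta(t,x)\|_p+\|\partial^2_\theta u_\theta(t,x)\|_p\le C_{p,\eta}\,r_0^{-d}\,e^{\eta\|h\|^2}.$$

*Proof.* Let $\psi$ be the potential of $h$. The derivatives $U=\partial_\theta u_\theta$ and $U'=\partial^2_\theta u_\theta$ vanish up to time $r_0$. They solve
$$
\begin{aligned}
(\partial_r-\tfrac12\Delta)U&=\rho'(u_\theta)U\,(\dot W^\varepsilon+\theta\psi)+\rho(u_\theta)\psi,\\
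(\partial_r-\tfrac12\Delta)U'&=\big(\rho'(u_\theta)U'+\rho''(u_\theta)U^2\big)(\dot W^\varepsilon+\theta\psi)+2\rho'(u_\theta)U\psi .
\end{aligned}
$$
Estimate (2.5) and Lemma 2.2 with $J=J_0$ bound first $u_\theta$ and then $U$.

For $U'$, use $J(r,\cdot)=G(r,\cdot)*e^{|\cdot|^2/4t}$. By (2.2), $J_0+J_0^2\le Cr_0^{-d}J$ for $r\ge r_0$, so the same lemma applies. Powers of $\|h\|$ are absorbed by adjusting $\eta$.

The same estimates bound the difference quotients of $u_\theta$ and $U$. These quotients converge to the solutions of the displayed equations by the Fatou argument used for (2.6), since $\rho'$ and $\rho''$ are bounded and continuous. ∎

The next lemma turns a crossing of the level $y$ into a lower bound for the density at $y$.

**Lemma 4.2.** *In the setting of Lemma 4.1, suppose that $y>0$ and*
$$\mathbb P\big(u_0(t,x)>2y,\ u_{-1}(t,x)<y\big)\ge c_0>0 .$$
*Then for $0<\delta<y$ and $\eta>0$,*
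$$\mathbb P\big(y\le u^\varepsilon(t,x)\le y+\delta\big)\ge c\,\delta\,r_0^d\,e^{-(\frac12+2\eta)\|h\|^2}.$$
*The constant $c$ depends on $c_0$ and $\eta$, but not on $\varepsilon,h,r_0,y$ or $\delta$.*

*Proof.* By Lemma 4.1 and Kolmogorov's theorem, $\theta\mapsto u_\theta(t,x)$ has a $C^1$ version with
$$\mathbb E\sup_{|\theta|\le1}|\partial_\theta u_\theta(t,x)|\le Cr_0^{-d}e^{\eta\|h\|^2}.$$
Hence, for a large $C'$, the following three things happen together with probability at least $c_0/2$:

- the event in the hypothesis occurs;
- the supremum above is at most $C'r_0^{-d}e^{\eta\|h\|^2}$;
- $|W(h)|\le C'\|h\|$.

On this event, the set of $\theta\in[-1,0]$ with $u_\theta(t,x)\in[y,y+\delta]$ has length at least $\delta r_0^de^{-\eta\|h\|^2}/C'$. For each $\theta$, the Cameron–Martin formula gives
$$\mathbb P\big(y\le u^\varepsilon(t,x)\le y+\delta\big)=\mathbb E\big[\mathbf 1_{\{y\le u_\theta(t,x)\le y+\delta\}}\,e^{-\theta W(h)-\theta^2\|h\|^2/2}\big].$$
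Integrate this identity over $\theta\in[-1,0]$. ∎

### 4.2 Positivity and behavior at zero (Proof of Theorem 1.5)

**Step 1. Continuity and the upper bound.** Let $h^\circ_r=\mathbf 1_{[t/4,t/2]}(r)\,G(1,\cdot)$. Its potential $\psi$ is nonnegative. Uniformly in $\varepsilon$, it is at least $c$ on the set $\Sigma=[t/4,t/2]\times\{|y|\le1\}$.

Let $U,U'$ be the derivatives in Lemma 4.1 for $h^\circ$, evaluated at $\theta=0$ and at $(t,x)$. By Lemma 2.3 with $H=\rho'(u^\varepsilon)$,
$$U=\int_0^t\!\!\int G(t-r,x-y)\,Z_{r,y}\,\rho(u^\varepsilon(r,y))\,\psi(r,y)\,dy\,dr\ \ge\ c\iint_\Sigma Z_{r,y}\,u^\varepsilon(r,y)\,dy\,dr .$$
Here $Z_{r,y}$ is the average of $\mathcal E_t/\mathcal E_r$ over the bridge from $(r,y)$ to $(t,x)$. It is the solution of the linear equation with coefficient $H$, started from $\delta_y$ at time $r$, divided by its mean.

Apply (3.5) to $u^\varepsilon(r,y)$, and to $Z_{r,y}$ conditionally on $\mathcal F_r$. Both have negative moments of all orders, uniformly in $\varepsilon$ and in $(r,y)\in\Sigma$. By the Jensen and Cauchy–Schwarz inequalities, so does $U$.

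Gaussian integration by parts in the direction $h^\circ$ gives, for every test function $\phi$,
$$\mathbb E\,\phi'(u^\varepsilon(t,x))=\mathbb E\big[\phi(u^\varepsilon(t,x))\,\Theta\big],\qquad\Theta=\frac{W(h^\circ)}U+\frac{U'}{U^2}.$$
The variable $\Theta$ has mean zero, and its moments of every order are bounded uniformly in $\varepsilon$. So $u^\varepsilon(t,x)$ has the density
$$p^\varepsilon(y)=-\mathbb E[\Theta\,\mathbf 1_{\{u^\varepsilon(t,x)\le y\}}].$$

These densities are uniformly bounded. By the Cauchy–Schwarz inequality, they are then uniformly Hölder continuous of order $\frac12$. By (2.6) and the Arzelà–Ascoli theorem, they converge locally uniformly to a continuous density $p$ of $u(t,x)$. It vanishes on $(-\infty,0]$. Hölder's inequality gives
$$p(y)\le C_\eta\,\mathbb P(u(t,x)\le y)^{1-\eta}\qquad\text{for every }\eta\in(0,1).$$
Together with Theorem 1.2, this proves the upper bound in (b).

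**Step 2. The lower bound in (b).** Take $\bar h$ from Lemma 3.3, and let $y=e^{-(1-3\eta)s}$. By that lemma, Markov's inequality and (3.5), the hypothesis of Lemma 4.2 holds with $c_0=\frac12$ for large $s$ and small $\varepsilon$. Let $\varepsilon\to0$ and then $\delta\to0$. We obtain
$$\log p\big(e^{-(1-3\eta)s}\big)\ge-(1+4\eta)(1+\eta)^2I(s)/\lambda^2-C\log s,\qquad\lambda=\rho'(0).$$
Lemma 2.4 now completes the proof of (b).

**Step 3. Positivity.** Here we assume only (1.2). Fix $y>0$. Add the drift $\theta h^\circ$ to $W$, with $\theta>0$, and call the solution $u^+$. Its mild equation first gives $\mathbb Eu^+\ge J_0$. Substituting this back and using (1.4) gives $\mathbb Eu^+(t,x)\ge c\theta$.

By Lemma 4.1, the second moment of $u^+(t,x)$ is bounded uniformly in $\varepsilon$. Choose $\theta>4y/c$. The Paley–Zygmund inequality and the Cameron–Martin formula then give $c_0>0$, independent of $\varepsilon$, such that
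$$\mathbb P(u^\varepsilon(t,x)>2y)\ge2c_0 .$$

Next take $h$ from Lemma 2.5 at a level $s$. Choose $r_0\le1\wedge(t/2)$ with $b(s)(\int_0^{r_0}k)^{1/2}\le\frac14$. Let $\bar u$ be the solution with drift $-h\mathbf 1_{(r_0,t]}/\ell$. By Lemma 2.3, the Cauchy–Schwarz inequality and Lemma 2.1(2),
$$\mathbb E\bar u(t,x)\le J_0(t,x)\,\mathsf E_{t,x}\big[e^{-\Psi_t}e^{\Psi_{r_0}}\big]\le\sqrt2\,J_0(t,x)\,e^{(1-s)/2}.$$
Fix $s$ so large that $\mathbb P(\bar u(t,x)\ge y)\le c_0$ for all small $\varepsilon$. Lemma 4.2 then gives $\mathbb P(y\le u^\varepsilon(t,x)\le y+\delta)\ge c_y\delta$, with $c_y>0$ independent of $\varepsilon$ and $\delta$. Letting $\varepsilon\to0$ and then $\delta\to0$ gives $p(y)\ge c_y>0$. ∎
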